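\documentclass[11pt,letterpaper]{amsart}
\usepackage[top=3.5cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand\cK{\mathcal{K}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\cY{\mathcal{Y}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\bfe{\mathbf{e}}
\newcommand\tH{\widetilde{H}}
\newcommand\tL{\widetilde{\Lambda}}
\newcommand\fg{\mathfrak{g}}
\newcommand\so{\mathfrak{so}}
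\newcommand\sd{\mathsf{d}}
\newcommand\sh{\mathsf{h}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Mon}{Mon}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\dv}{div}

\title[Twisted derived Torelli and the Markman--Mukai lattice]{A twisted derived Torelli theorem for $K3^{[n]}$-type and the Markman--Mukai lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A hyper-K\"ahler variety $X$ of $K3^{[n]}$-type carries a natural Brauer class $\theta$. We show that the Markman--Mukai lattice determines $D^b(X,k\theta)$ for all $X$ if and only if $k-n+1$ is prime to $2n-2$. The case $k=n$ proves a conjecture of R.~Zhang in full.

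The main ingredient is a derived Torelli theorem for arbitrary Brauer classes: two twisted varieties of $K3^{[n]}$-type have equivalent or anti-equivalent derived categories if and only if there is a Hodge isometry of their twisted extended Mukai lattices which respects the natural class modulo $2n-2$ up to sign.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
All varieties are complex and projective, and all equivalences are exact and $\CC$-linear. Let $X$ be a hyper-K\"ahler variety of $K3^{[n]}$-type, $n\geq 2$. The lattice $H^2(X,\ZZ)$ is the orthogonal complement of a primitive vector $v$ of square $2n-2$ in the Markman--Mukai lattice $L(X)$. If $X$ is a moduli space of stable objects on a $K3$ surface $S$, then $L(X)$ is the Mukai lattice of $S$, which determines $D^b(S)$. This raises the question of which derived categories attached to $X$ depend only on $L(X)$.

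The category $D^b(X)$ is in general not one of them \cite[Theorem 5.13]{MM}. However, the choice of $v$ gives an orientation of $L(X)$ and a class $\theta_v\in H^2(X,\ZZ/(2n-2))$, hence a Brauer class $[\theta_v]$; the definitions are recalled in Section~\ref{sec:lattice}. Zhang proposed that the twist by $n\theta_v$ has the desired property.

\begin{conjecture}[{\cite[Conjecture 1.2]{Z}}]\label{conj}
Let $X,Y$ be varieties of $K3^{[n]}$-type and let $\phi:(L(X),v)\to(L(Y),w)$ be a Hodge isometry. Put $\epsilon=1$ or $\epsilon=-1$ according as $\phi$ preserves or reverses the orientations. Then
\[D^b(X,[n\theta_v])\cong D^b(Y,[\epsilon n\theta_w]).\]
\end{conjecture}

For birational $X$ and $Y$ with the induced isometry, this follows from the twisted D-equivalence theorem of Maulik, Shen, Yin and Zhang \cite{MSYZ}. Zhang proved the conjecture when $\phi(v)$ and $w$ span a primitive sublattice of $L(Y)$, and deduced it for moduli spaces on a $K3$ surface \cite[Theorems 1.4 and 1.5]{Z}. Related equivalences for varieties with a Lagrangian fibration are constructed in \cite{ADM,KK,BH,HS1}. We prove the conjecture with no restriction, and we find all multiples of $\theta_v$ for which the same statement is true.

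\begin{theorem}\label{thm:main}
Let $n\geq 2$ and $k\in\ZZ$. The following are equivalent.
\begin{enumerate}
\item For all $X,Y,\phi,\epsilon$ as in Conjecture~\ref{conj}, there is an equivalence
\[D^b(X,[k\theta_v])\cong D^b(Y,[\epsilon k\theta_w]).\]
\item $\gcd(k-n+1,\,2n-2)=1$.
\end{enumerate}
In particular, Conjecture~\ref{conj} holds.
\end{theorem}

We derive this from a Torelli theorem which applies to every Brauer class. Let $\delta_v\in H^2(X,\ZZ)$ be a lift of $\theta_v$. A class $A\in H^2(X,\QQ)$ defines a twisted extended Mukai lattice $\tH(X,A,\ZZ)$, which is the lattice $H^2(X,\ZZ)\oplus U$ with an orientation and a twisted Hodge structure. We call an isometry $\psi$ between two such lattices \emph{$\theta$-compatible} if its reduction modulo $2n-2$ sends $\theta_v$ to $\pm\theta_w$.

\begin{theorem}\label{thm:torelli}
Let $X,Y$ be varieties of $K3^{[n]}$-type, $A\in H^2(X,\QQ)$ and $B\in H^2(Y,\QQ)$.
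\begin{enumerate}
\item Let $\psi:\tH(X,A,\ZZ)\to\tH(Y,B,\ZZ)$ be a $\theta$-compatible Hodge isometry. Put $\epsilon=1$ or $\epsilon=-1$ according as $\psi$ preserves or reverses the orientations. Then
\begin{equation}\label{eq:torelli}
D^b\bigl(X,\bigl[A+\tfrac{\delta_v}{2}\bigr]\bigr)\cong D^b\bigl(Y,\epsilon\bigl[B+\tfrac{\delta_w}{2}\bigr]\bigr).
\end{equation}
\item Conversely, if \eqref{eq:torelli} holds for some $\epsilon=\pm1$, then there is a $\theta$-compatible Hodge isometry $\tH(X,A,\ZZ)\cong\tH(Y,B,\ZZ)$.
\end{enumerate}
\end{theorem}

Part (1) was known when $\psi$ has non-zero rank and maps a lift of $\theta_v$ of square $2-2n$ in $H^2(X,\ZZ)$ to a similar class in $H^2(Y,\ZZ)$ \cite[Theorem 3.8]{Z}. This condition is the source of the primitivity assumption in \cite{Z}. For trivial Brauer classes, and without $\theta$-compatibility, part (2) is due to Beckmann \cite{Bec} and Markman \cite{Mobs}, and we reduce to their theorem. We do not prove that the isometry in (2) can be taken orientation-preserving when $\epsilon=1$. Thus Theorem~\ref{thm:torelli} classifies the twisted derived categories up to passing to the opposite category.

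For moduli spaces on a $K3$ surface we obtain the following sharp form of \cite[Theorem 1.5]{Z}. Here $M_w$ is the moduli space of stable objects of class $w$ for a generic stability condition.

\begin{theorem}\label{thm:k3}
Let $S$ be a projective $K3$ surface. Let $w\in\tH^{1,1}(S,\ZZ)$ be primitive with $w^2=2n-2\geq2$, and let $\dv(w)$ be its divisibility in $\tH^{1,1}(S,\ZZ)$. Then
\[D^b(M_w,[k\theta_w])\cong D^b(S^{[n]})\quad\Longleftrightarrow\quad\gcd(k-n+1,\dv(w))=1.\]
\end{theorem}

Let us describe the proof of Theorem~\ref{thm:torelli}(1). We fix $\psi$ as an isometry of lattices and let the period vary. At a period of maximal Picard rank, $\psi$ is induced by a composite of two equivalences given by Markman's hyperholomorphic bundles \cite{M24}. The composite kernel is only a complex, so the theory of stable bundles on twistor families does not apply to it. Instead, a count of obstructions shows that it deforms to all nearby periods, projective or not. By Ratner's theorem, every period can be moved into such a neighbourhood by a change of markings.

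The idea of composing two equivalences on a special variety and deforming the result appears in \cite{KK} and \cite{HS2}, where the composite is a stable bundle. Kernels which are complexes are deformed in \cite{HMS,AT}. The use of Ratner's theorem on hyper-K\"ahler period domains is due to Verbitsky \cite{Ver}.

\section{Lattice-theoretical results}\label{sec:lattice}
From now on we write $m:=2n-2$.

\subsection{Twisted extended Mukai lattices}
We use the conventions of \cite[Section 2]{Z}; see also \cite[Section 9]{M11}. The lattice $L(X)$ is even and unimodular of signature $(4,20)$, and its $(2,0)$-part is spanned by the symplectic form $\sigma_X$. If $h$ is a K\"ahler class, then $\mathrm{Re}\,\sigma_X,\mathrm{Im}\,\sigma_X,h$ orient the positive directions of $H^2(X,\ZZ)=v^\perp$, and $\mathrm{Re}\,\sigma_X,\mathrm{Im}\,\sigma_X,h,v$ orient those of $L(X)$. There is a class $\delta_v\in H^2(X,\ZZ)$ with
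\[\delta_v^2=-m,\qquad (\delta_v-v)/m\in L(X).\]
Its reduction modulo $m$ is $\theta_v$, and $[\theta_v]=[\delta_v/m]$ in $\Br(X)=H^2(X,\QQ)/(H^2(X,\ZZ)+\NS(X)_\QQ)$. The class $\delta_v/m$ generates the discriminant group of $H^2(X,\ZZ)$. An isometry $H^2(X,\ZZ)\to H^2(Y,\ZZ)$ is a parallel transport operator if and only if it preserves orientations and sends $\theta_v$ to $\pm\theta_w$ \cite[Theorem 9.8]{M11}.

For rational vectors $u,x$ of an even lattice with $u^2=\langle u,x\rangle=0$, the Eichler transvection is the unipotent isometry
\[t(u,x)(y)=y-\langle x,y\rangle u+\langle u,y\rangle x-\tfrac12x^2\langle u,y\rangle u.\]
It preserves the orientation. If $u$ and $x$ are integral, then it is integral and acts trivially on the discriminant group. In an even lattice containing two orthogonal hyperbolic planes we have the following facts \cite[Section 3]{GHS}. A product of integral transvections moves any given vector into the orthogonal complement of the first plane. Any two vectors of divisibility $1$ and equal square are related by such a product (\emph{Eichler's criterion}).

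Let $U=\ZZ e\oplus\ZZ f$ with $e^2=f^2=0$ and $\langle e,f\rangle=-1$. For $B$ orthogonal to $U$, put $\bfe^B:=t(f,-B)$ and $E_B:=t(e,B)$. Thus
\[\bfe^B(re+c+sf)=re+(c+rB)+\bigl(s+\langle c,B\rangle+\tfrac r2B^2\bigr)f.\]
The lattice $\tH(X,A,\ZZ)$ is $H^2(X,\ZZ)\oplus U$. Its $(2,0)$-part is spanned by the \emph{twisted period} $\bfe^A(\sigma_X)$, and it is oriented by $\mathrm{Re}\,\sigma_X,\mathrm{Im}\,\sigma_X,e-f,h$. The twisted period determines $\sigma_X$, and it determines $A$ modulo $\NS(X)_\QQ$.

\subsection{Comparison with the Markman--Mukai lattice}
We give $L(X)\oplus U$ the Hodge structure in which $U$ is of type $(1,1)$, and we orient it by appending $e-f$ to the orientation of $L(X)$. For $j=1$, the following two statements amount to \cite[Theorem 1.3]{Z} and its proof.

\begin{lemma}\label{lem:perp}
For $j\in\ZZ$, the lattice $\tH(X,j\delta_v/m,\ZZ)$ is Hodge isometric to $(v+jf)^\perp\subset L(X)\oplus U$. A Hodge isometry $g:L(X)\oplus U\to L(Y)\oplus U$ with $g(v+jf)=w+jf$ induces a $\theta$-compatible Hodge isometry
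\[\psi:\tH(X,j\delta_v/m,\ZZ)\to\tH(Y,j\delta_w/m,\ZZ),\]
which preserves orientations if and only if $g$ does.
\end{lemma}
\begin{proof}
The integral isometry $\iota_X:=\bfe^{j(v-\delta_v)/m}$ of $L(X)\oplus U$ sends $v$ to $v+jf$ and $\bfe^{j\delta_v/m}(\sigma_X)$ to $\sigma_X$. This gives the first claim. The isometry $\iota_Y^{-1}g\iota_X$ sends $v$ to $w$; let $\psi$ be its restriction to $v^\perp$. The claim on orientations follows. Since $(\delta_v-v)/m$ is integral, so is $(\psi(\delta_v)-w)/m$. Hence $\psi(\delta_v)\equiv\delta_w$ modulo $m$.
\end{proof}

\begin{proposition}\label{prop:lattice}
Let $\phi:(L(X),v)\to(L(Y),w)$ be a Hodge isometry and let $\gcd(j,m)=1$. Then there is a $\theta$-compatible Hodge isometry $\tH(X,j\delta_v/m,\ZZ)\to\tH(Y,j\delta_w/m,\ZZ)$ which preserves orientations if and only if $\phi$ does.
\end{proposition}
\begin{proof}
Identify $L(X)$ with $L:=L(Y)$ by $\phi$. Let $V$ be the space of rational $(1,1)$-classes of $L\oplus U$. It has signature $(3,\rho)$, where $\rho\geq1$ is the Picard rank of $Y$. The group $\Spin(V)$ acts on $(L\oplus U)_\QQ$, trivially on $V^\perp$, by orientation-preserving Hodge isometries. For a prime $p$, let $K_p\subset\Spin(V)(\QQ_p)$ be the open subgroup preserving $(L\oplus U)\otimes\ZZ_p$. By Lemma~\ref{lem:perp}, it suffices to find $g\in\Spin(V)(\QQ)$ which lies in every $K_p$ and sends $x:=v+jf$ to $w+jf$.

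Since $\langle v,v-w\rangle=\frac12(v-w)^2$, both
\[g_0:=E_{(v-w)/j}\qquad\text{and}\qquad g_1:=\bfe^{(j-1)w/m}\circ E_{v-w}\circ\bfe^{(1-j)v/m}\]
send $x$ to $w+jf$. They are products of unipotent elements, so they lift to $\Spin(V)(\QQ)$. We have $g_0\in K_p$ for $p\nmid j$. We have $g_1\in K_p$ for $p\nmid m$, and in particular for $p\mid j$.

The element $g_0^{-1}g_1$ lies in the stabilizer $\Spin(x^\perp)$ of $x$. The space $x^\perp\subset V$ has signature $(2,\rho)$, so it is indefinite of dimension at least $3$. By strong approximation \cite[Theorem 7.12]{PR}, the rational points of $\Spin(x^\perp)$ are dense in its finite adelic points. Hence there is $g_2\in\Spin(x^\perp)(\QQ)$ with $g_2\in g_0^{-1}g_1K_p$ for $p\mid j$ and $g_2\in K_p$ for $p\nmid j$. Take $g=g_0g_2$.
\end{proof}

\subsection{Isometries of non-zero rank}
Fix an oriented lattice $\Lambda$ with a class $\delta$, isomorphic to $(H^2(X,\ZZ),\delta_v)$, and put $\tL:=\Lambda\oplus U$. Let $\Gamma\subset O(\tL)$ be the group of orientation-preserving $\theta$-compatible isometries. It contains $-\id$ and all integral transvections. Put $\Mon:=\Gamma\cap O(\Lambda)$. The stabilizer of $f$ in $\Gamma$ is
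\[\Gamma_f=\{\bfe^\lambda\circ\gamma:\lambda\in\Lambda,\ \gamma\in\Mon\}.\]

A \emph{marking} of a manifold $X$ of $K3^{[n]}$-type will always mean an orientation-preserving isometry $H^2(X,\ZZ)\to\Lambda$ which sends $\theta_v$ to $\pm\delta$ modulo $m$. We use it to identify the two lattices. Marked manifolds form one connected component of the usual marked moduli space. A \emph{period} is a line $\CC\sigma\subset\Lambda_\CC$ with $\sigma^2=0$ and $\langle\sigma,\bar\sigma\rangle>0$; we denote it simply by $\sigma$. We call $\sigma$ \emph{projective} if it is orthogonal to a positive vector of $\Lambda$. Every period is the period of a marked manifold, and this manifold is projective if and only if its period is \cite{Huy}. We call $\sigma$ \emph{rational} if the plane spanned by $\mathrm{Re}\,\sigma$ and $\mathrm{Im}\,\sigma$ is defined over $\QQ$. Rational periods are projective.

The \emph{rank} of $\psi\in O(\tL_\QQ)$ is $r(\psi):=-\langle\psi(f),f\rangle$. Suppose that $r=r(\psi)\neq0$. As in \cite[Proposition 3.4]{Z}, there are unique $A_\psi,B_\psi\in\Lambda_\QQ$ with $\psi^{-1}(f)=r\bfe^{A_\psi}(e)$ and $\psi(f)=r\bfe^{B_\psi}(e)$, and
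\begin{equation}\label{eq:tau}
\tau_\psi:=\bfe^{-B_\psi}\circ\psi\circ\bfe^{A_\psi}\quad\text{satisfies}\quad \tau_\psi(f)=re,\quad\tau_\psi(e)=f/r.
\end{equation}
So $\tau_\psi$ preserves $\Lambda_\QQ$, and we put $F_\psi:=-\tau_\psi|_{\Lambda_\QQ}$. We have
\begin{equation}\label{eq:pairing}
\langle\psi^{-1}(f),\bfe^A(\sigma)\rangle=r\langle A_\psi-A,\sigma\rangle.
\end{equation}
Consequently, if $X,Y$ are marked and $\psi$ maps the line of $\bfe^A(\sigma_X)$ to that of $\bfe^B(\sigma_Y)$, then
\begin{equation}\label{eq:hodge}
A-A_\psi\in\NS(X)_\QQ,\qquad B-B_\psi\in\NS(Y)_\QQ,\qquad F_\psi(\sigma_X)=\sigma_Y.
\end{equation}

The next lemma allows us to avoid rank zero.

\begin{lemma}\label{lem:move}
Let $X$ be a marked variety and let $y\neq0$ be an integral $(1,1)$-class of $\tH(X,A,\ZZ)$. There is a Hodge isometry $\gamma\in\Gamma$ of $\tH(X,A,\ZZ)$ with $\langle\gamma(f),y\rangle\neq0$.
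\end{lemma}
\begin{proof}
The lattice $N$ of integral $(1,1)$-classes is non-degenerate of rank at least $3$ and contains $f$. So its quadric of isotropic lines is irreducible, and the rational points are Zariski dense in it. Choose an isotropic $u\in N$ orthogonal to neither $f$ nor $y$, and choose $x\in N\cap u^\perp$ with $x^2\neq0$. Then $\langle t(u,lx)(f),y\rangle$ is a polynomial of degree exactly $2$ in $l$. Take $\gamma=t(u,lx)$ for a large integer $l$.
\end{proof}

\begin{definition}
An element $\psi\in\Gamma$ is \emph{elementary} if $r(\psi)\geq2$ and the map $\tL\to\ZZ^2$, $x\mapsto(\langle f,x\rangle,\langle\psi(f),x\rangle)$, is surjective.
\end{definition}
If $\psi(f)=re+\beta+sf$, then surjectivity means that $\gcd(r,\dv\beta)=1$, where $\dv\beta$ generates the ideal $\langle\beta,\Lambda\rangle$.

\begin{lemma}\label{lem:coset}
Any two elementary isometries of the same rank lie in the same double coset of $\Gamma_f$.
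\end{lemma}
\begin{proof}
We must show that the $\Gamma_f$-orbit of $\psi(f)=re+\beta+sf$ depends only on $r$. Applying $\bfe^\lambda$ with $\langle\beta,\lambda\rangle\equiv-s$ modulo $r$, we may assume $s=rs'$ with $s'\in\ZZ$. Applying an element of $\Mon$, we may assume that $\beta$ is orthogonal to a hyperbolic plane $U'\subset\Lambda$. Choose a primitive $u\in U'$ with $u^2=-2s'$. Then $\bfe^u$ sends our vector to $re+(\beta+ru)$. The vector $\beta+ru$ is isotropic of divisibility $\gcd(\dv\beta,r)=1$. By Eichler's criterion, such vectors form a single $\Mon$-orbit.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $\psi\in\Gamma$ have rank $r>0$, and let $\sigma$ be a rational period. There is $\chi\in\Gamma$ such that $\chi$ and $\psi\chi$ are elementary and $\chi(f)$ is orthogonal to $\tilde\sigma:=\bfe^{A_\psi}(\sigma)$.
\end{lemma}
\begin{proof}
Put $f':=\psi^{-1}(f)$. The vectors $f$ and $f'$ are orthogonal to $\tilde\sigma$, and $\langle f,f'\rangle=-r$. Let $C\subset\tL$ be the sublattice orthogonal to $f$, $f'$ and $\tilde\sigma$. As $\sigma$ is rational, $C$ has signature $(1,20)$. The lattice $\tL$ is the orthogonal complement of a vector in an even unimodular lattice of rank $26$, so the discriminant group of $C$ is generated by at most $5$ elements. By \cite[Corollary 1.13.5]{Nik}, $C$ contains a hyperbolic plane $U'$. Choose a primitive $u\in U'$ with $u^2=8r$ and put
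\[f'':=2f+2f'+u.\]
This vector is isotropic and orthogonal to $\tilde\sigma$, and $\langle f'',f\rangle=\langle f'',f'\rangle=-2r$. Some vector of $U'$ pairs to $1$ with $f''$ and to $0$ with $f$ and $f'$. Since $f$ and $f'$ have divisibility $1$, each of the pairs $(f,f'')$ and $(f',f'')$ defines a surjection $\tL\to\ZZ^2$. By Eichler's criterion there is $\chi\in\Gamma$ with $\chi(f)=f''$. Both $\chi$ and $\psi\chi$ are elementary of rank $2r$.
\end{proof}

\subsection{Orbit closures}
The following lemma is a consequence of Verbitsky's description of orbit closures; see the erratum to \cite{Ver}, and \cite{BL}. We include the derivation from Ratner's theorem.

\begin{lemma}\label{lem:ratner}
Let $\Gamma'\subset O(\Lambda)$ be a subgroup of finite index. The closure of the $\Gamma'$-orbit of any period contains a rational period.
\end{lemma}
\begin{proof}
We may assume that $\Gamma'$ is contained in $G:=SO^0(\Lambda_\RR)$, where it is a lattice. We regard the period as an oriented positive plane $P$. The group $H:=SO^0(P^\perp)\cong SO^0(1,20)$ fixes $P$ and is generated by unipotent one-parameter subgroups. By Ratner's theorem \cite{Rat}, the closure of $\Gamma'H$ is $\Gamma'S$ for a closed connected subgroup $S\supset H$ in which $S\cap\Gamma'$ is a lattice. So it is enough to find a rational plane in $S\cdot P$.

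The isotypic decomposition of $\mathrm{Lie}(G)$ under $H$ is $\so(P^\perp)\oplus(P\otimes P^\perp)\oplus\so(P)$. Hence $\mathrm{Lie}(S)$ is the sum of $\so(P^\perp)$, of $P'\otimes P^\perp$ for a subspace $P'\subset P$, and possibly of $\so(P)$. If $P'=P$, then $S=G$ and we are done.

If $P'$ is a line, then $\so(P)$ cannot occur, and $S=SO^0(u^\perp)$ for some $u\in P$. By the Borel density theorem, $\RR u$ is the fixed space of $S\cap\Gamma'$, so it is rational. The group $S\cong SO^0(2,20)$ is transitive on positive rays in $u^\perp$, and thus $S\cdot P$ contains a rational plane.

If $P'=0$, then $S$ is $H$ or $H\times SO(P)$. The group $S\cap\Gamma'$ projects to a lattice in $H$, so its commutator subgroup is a Zariski dense subgroup of $H$. Its fixed space is $P$, which is therefore rational.
\end{proof}

\section{Equivalences via deformation of kernels}\label{sec:equiv}
In this section we prove Theorem~\ref{thm:torelli}(1).

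\subsection{Twisted kernels}\label{subsec:kernels}
Let $Z$ be a product of varieties of $K3^{[n]}$-type. A class $a\in H^2(Z,\QQ/\ZZ)$ is represented by a \v{C}ech cocycle of roots of unity, and we speak of sheaves \emph{of twist $a$}. We fix the sign so that the formal $l$-th root of a line bundle $L$ has twist $-c_1(L)/l$. The bounded derived category of coherent sheaves of twist $a$ is $D^b(Z,[a])$.\footnote{The opposite sign convention for Brauer classes leads to the same theorems, because $D^b(Z,-\alpha)$ is the opposite category of $D^b(Z,\alpha)$.} By Gabber's theorem $[a]$ comes from an Azumaya algebra. So GAGA holds for twisted complexes, and each of them is represented by a bounded complex of twisted vector bundles.

Since the cocycle is locally constant, twisted bundles admit Hermitian metrics and connections. Chern--Weil theory then defines a multiplicative Chern character $\ch$, whose components are rational classes of type $(p,p)$. It satisfies Riemann--Roch, as one sees by tensoring with a twisted bundle pulled back from the target.

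A \emph{pair} $(X,A)$ consists of a marked variety $X$ and a class $A\in\Lambda_\QQ$. We write $D(X,A)$ for the derived category of sheaves of twist $A+\delta/2$. A \emph{kernel} from $(X,A)$ to $(Y,B)$ is a perfect complex $K$ on $X\times Y$ of twist $(-A-\delta/2,B+\delta/2)$ whose Fourier--Mukai functor $D(X,A)\to D(Y,B)$ is an equivalence. Every equivalence has a kernel \cite{CS}. The class $\ch(K)\sqrt{\td}$ induces an isomorphism
\[\Phi_K^H:H^*(X,\QQ)\to H^*(Y,\QQ),\]
compatibly with composition.

The Looijenga--Lunts--Verbitsky algebra $\so(\tL_\QQ)$ acts faithfully on $H^*(X,\QQ)$, and the action is constant in families; see \cite{Tae}. Multiplication by $\exp(\lambda)$ corresponds to $\bfe^\lambda$. The grading operator acts on $e,\Lambda,f$ with weights $-2,0,2$. The Hodge operator $p-q$ belongs to $\so(\Lambda_\CC)$, and its $2$-eigenspace in $\tL_\CC$ is $\CC\sigma_X$.

\begin{definition}
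An isomorphism $\Phi:H^*(X,\QQ)\to H^*(Y,\QQ)$ has \emph{type} $\tau\in O(\tL_\QQ)$ if $\Phi\circ\xi=(\tau\xi\tau^{-1})\circ\Phi$ for all $\xi\in\so(\tL_\QQ)$. A kernel $K$ has type $\tau$ if $\Phi^H_K$ does. A kernel from $(X,A)$ to $(Y,B)$ \emph{realizes} $\psi\in O(\tL_\QQ)$ if it has type $\bfe^{-B}\circ\psi\circ\bfe^A$.
\end{definition}

A type, if it exists, is unique up to sign. We will use the following properties.
\begin{enumerate}
\item[(K1)] Composites and inverses of kernels realize the corresponding composites and inverses of isometries.
\item[(K2)] If $K$ realizes $\psi$, then $\psi$ maps the twisted period of the source to that of the target. Indeed, $\Phi_K^H$ commutes with the Hodge operators, so its type maps $\CC\sigma_X$ to $\CC\sigma_Y$.
\item[(K3)] If $A-A'\in\NS(X)_\QQ$, then the identity is realized from $(X,A)$ to $(X,A')$. One tensors with a root of a line bundle, chosen so that its first Chern class is $A-A'$.
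\item[(K4)] For $\lambda\in\Lambda$ and $\gamma\in\Mon$, the identity functor realizes $\bfe^\lambda\circ\gamma$ from $(X,A)$ to $(X^\gamma,\gamma A+\lambda)$. Here $X^\gamma$ is $X$ with its marking composed with $\gamma$.
\end{enumerate}

\begin{lemma}\label{lem:ext}
Every kernel $K$ satisfies $\dim\Ext^2(K,K)\leq23$.
\end{lemma}
\begin{proof}
Convolution with $K$ is an equivalence between the twisted derived categories of $X\times X$ and $X\times Y$, and it sends $\cO_\Delta$ to $K$. The local Ext sheaves of $\cO_\Delta$ are $\bigwedge^qT_X$, as in the untwisted case. The local-to-global spectral sequence gives the bound
\[h^2(\cO_X)+h^1(T_X)+h^0({\textstyle\bigwedge^2}T_X)=1+21+1.\qedhere\]
\end{proof}

\subsection{Markman's bundles}
We need two known results. The first is the twisted D-equivalence theorem, in the form given in \cite[Theorem 3.1]{Z}.

\begin{theorem}[\cite{MSYZ}]\label{thm:D}
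If two marked varieties $X,X'$ have the same period, then $D(X,A)\cong D(X',A)$ for every $A\in\Lambda_\QQ$.
\end{theorem}

For the second, let $r\geq2$ and $s\geq1$ be coprime. Let $S$ be a $K3$ surface with $\Pic(S)=\ZZ H$ and $H^2=2rs$. Let $M$ be the $K3$ surface parametrizing stable bundles on $S$ with Mukai vector $(r,H,s)$. A universal bundle $\cU$ induces an orientation-preserving isometry $\tH(M,\ZZ)\to\tH(S,\ZZ)$. We extend it to the extended Mukai lattices of $M^{[n]}$ and $S^{[n]}$ by $\delta_{M^{[n]}}\mapsto\pm\delta_{S^{[n]}}$. After choosing markings we obtain $\psi_r\in\Gamma$, which is elementary of rank $r$ for either sign. Markman attaches to $\cU$ a vector bundle $\cU^{[n]}$ on $M^{[n]}\times S^{[n]}$ by means of the Bridgeland--King--Reid equivalence. Let $\mathcal E_r$ be the twisted bundle with $c_1=0$ obtained by tensoring $\cU^{[n]}$ with a root of a line bundle.

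\begin{theorem}[\cite{M24,KK,MSYZ}]\label{thm:markman}
For a suitable choice of the sign in $\psi_r$, the following hold.
\begin{enumerate}
\item $\mathcal E_r$ is a kernel from $(M^{[n]},A_{\psi_r})$ to $(S^{[n]},B_{\psi_r})$ of type $\tau_{\psi_r}$.
\item For every marked variety $X$ there are a marked variety $Y$ and a deformation of marked manifolds from $(M^{[n]},S^{[n]})$ to $(X,Y)$ along which $\mathcal E_r$ deforms as a twisted bundle with trivial determinant. The resulting bundle on $X\times Y$ induces an equivalence.
\end{enumerate}
\end{theorem}
Part (1) is the computation of the cohomological action of $\cU^{[n]}$ in \cite[Section 7]{M24}. In part (2), the existence of $Y$ and of the deformation is proved in \cite[Sections 5 and 8]{M24}, and the equivalence is \cite[Theorem 2.3]{KK}. Summaries, including the twists, can be found in \cite[Theorem 1.3]{MSYZ} and \cite[Theorem 3.2]{Z}.

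\begin{lemma}\label{lem:elementary}
Let $(X,A)$ be a pair and let $\psi\in\Gamma$ be elementary, with $\psi^{-1}(f)$ orthogonal to $\bfe^A(\sigma_X)$. Then $\psi$ is realized by a kernel from $(X,A)$ to some pair.
\end{lemma}
\begin{proof}
By (K1) and (K4), the validity of the statement for all $(X,A)$ depends only on the double coset $\Gamma_f\psi\Gamma_f$. By Lemma~\ref{lem:coset} we may assume $\psi=\psi_r$. By \eqref{eq:pairing} and (K3) we may assume $A=A_{\psi_r}$. The twist and the Chern character are constant along the deformation of Theorem~\ref{thm:markman}(2). So the deformed bundle is a kernel from $(X,A_{\psi_r})$ to $(Y,B_{\psi_r})$ of type $\tau_{\psi_r}$.
\end{proof}

\subsection{Deforming a kernel}
The next statement makes no stability assumption on the kernel.

\begin{proposition}\label{prop:open}
Let $\psi\in O(\tL_\QQ)$ have non-zero rank, and let $K$ be a kernel from $(X,A)$ to $(Y,B)$ of type $\tau_\psi$. For every projective period $\sigma$ sufficiently close to $\sigma_X$, there are marked varieties $X',Y'$ with periods $\sigma,F_\psi(\sigma)$ and a kernel from $(X',A)$ to $(Y',B)$ of type $\tau_\psi$.
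\end{proposition}
\begin{proof}
Put $Z:=X\times Y$ and $F:=F_\psi$. We apply Kuranishi's method to the superconnections of Block \cite{Blo}; compare \cite{Wei}.

\medskip\noindent{\it Step 1: The Chern character.}
By \eqref{eq:tau}, $\tau_\psi$ conjugates the grading operator to its negative. So $\Phi_K^H$ maps $H^i(X)$ isomorphically onto $H^{4n-i}(Y)$, and $\ch(K)\sqrt{\td}$ lies in $\bigoplus_iH^i(X)\otimes H^i(Y)$. In particular
\[\rk K\neq0,\qquad c_1(K)=0.\]
Let $\kappa\in H^2(X)\otimes H^2(Y)$ be the component of degree $4$. Viewed as a map $H^2(X)\cong H^2(X)^\vee\to H^2(Y)$, it is non-zero and intertwines each $\xi\in\so(\Lambda_\QQ)$ with $F\xi F^{-1}$. By Schur's lemma it is a non-zero multiple of $F$.

The product $\Def(X)\times\Def(Y)$ of the Kuranishi spaces is smooth of dimension $42$; we shrink it freely. Let $T$ be the locus of those $t=(t_1,t_2)$ for which $F$ maps the period of $X_{t_1}$ to that of $Y_{t_2}$. By the local Torelli theorem, $T$ is smooth of dimension $21$. If $\kappa$ is of type $(2,2)$ on $Z_t:=X_{t_1}\times Y_{t_2}$, then $t\in T$.

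\medskip\noindent{\it Step 2: The deformation equation.}
Represent $K$ by a bounded complex $(E,d)$ of twisted holomorphic bundles. Choose Hermitian metrics, with Chern connection $\nabla$ and curvature $R$. Let $\str$ be the supertrace, extended by zero to endomorphisms of non-zero degree. By Step~1 and the $\partial\bar\partial$-lemma, we can multiply all the metrics by one function so that $\str R=0$.

The complex structure of $Z_t$ is given by a Beltrami differential $\varphi(t)\in A^{0,1}(T_Z)$ which is holomorphic in $t$. Its antiholomorphic tangent bundle is the graph of $\varphi(t)$. Restriction of forms to this graph is a homomorphism of algebras
\[\pi_t:A^*(Z,\CC)\to A^{0,*}(Z)\]
depending holomorphically on $t$. It is the identity on $A^{0,*}(Z)$, and its kernel $I_t$ is the differential ideal generated by the $(1,0)$-forms of $Z_t$. Thus $\nabla$ descends to an operator $\nabla_t$ on $A^{0,*}(Z,E)$. Put $D_t:=\nabla_t+d$, with the usual sign rule, and
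\[\fg^i:=\Bigl\{u\in\bigoplus_{p+q=i}A^{0,p}(Z,\End^qE):\ \str u=0\Bigr\}.\]
For $u\in\fg^1$ we have
\[\Theta(t,u):=(D_t+u)^2=\pi_t(R)+[\nabla_t,d]+[D_t,u]+u^2\ \in\fg^2.\]
We wish to solve $\Theta(t,u)=0$.

Since $D_0^2=0$, the operator $\sd:=[D_0,-]$ makes $\fg$ an elliptic complex. As $\rk K\neq0$, we have $\Ext^2(K,K)=H^2(\fg)\oplus H^2(\cO_Z)$. Lemma~\ref{lem:ext} and $h^2(\cO_Z)=2$ give
\begin{equation}\label{eq:21}
\dim H^2(\fg)\leq21.
\end{equation}

\medskip\noindent{\it Step 3: The obstruction map.}
Let $\mathsf G$ be the Green operator, $\mathsf H$ the harmonic projection and $\sh:=\sd^*\mathsf G$, so that $\id=\mathsf H+\sd\sh+\sh\sd$. We complete $\fg^1$ in a Sobolev norm $\|\cdot\|_l$ with $l$ large. The operator $\sh$ gains one derivative, so
\[(t,u)\mapsto u+\sh\bigl(\Theta(t,u)-\sd u\bigr)\]
is a holomorphic map with values in this completion. It vanishes at $(0,0)$, where its derivative in $u$ is the identity. By the implicit function theorem it has a zero $u(t)$, holomorphic in $t$, with $u(0)=0$. Put $\Theta(t):=\Theta(t,u(t))$. Since $u(t)$ lies in the image of $\sd^*$, we have $\sh\sd u(t)=u(t)$. Hence $\sh\Theta(t)=0$, that is, $\sd^*\Theta(t)=0$.

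It follows that $u(t)$ satisfies
\[\Bigl(\sd\sd^*+\sd^*\sd-\sum_i\frac{\partial^2}{\partial z_i\partial\bar z_i}\Bigr)u+\sd^*\bigl(\Theta(t,u)-\sd u\bigr)=0,\]
where the $z_i$ are holomorphic coordinates of $t$. For small $t$ this is a semilinear elliptic equation on $Z\times\Def(X)\times\Def(Y)$. So $u$ is smooth there.

Put $o(t):=\mathsf H\Theta(t)\in H^2(\fg)$. This is a holomorphic function with $o(0)=0$. Suppose that $o(t)=0$. Then $\Theta(t)=\sh\sd\Theta(t)$. The Bianchi identity $[D_t+u(t),\Theta(t)]=0$ gives
\[\|\Theta(t)\|_{l-1}=\bigl\|\sh[\nabla_t-\nabla_0+u(t),\Theta(t)]\bigr\|_{l-1}\leq c\,|t|\,\|\Theta(t)\|_{l-1}\]
for a constant $c$. Therefore, for small $t$, the equation $o(t)=0$ implies $\Theta(t)=0$.

\medskip\noindent{\it Step 4: The obstruction vanishes along $T$.}
Suppose that $o(t)=0$, and consider the superconnection $\mathbb A:=\nabla+d+u(t)$ on $E$. Its curvature satisfies $\pi_t(\mathbb A^2)=\Theta(t)=0$, so it has coefficients in $I_t$. Hence the closed form $\str(\mathbb A^4)$ lies in $I_t^2$. By the Chern--Weil transgression formula it is cohomologous to $\str(R^2)$. Taking components of degree $4$, we see that $\ch_2(K)$ lies in the second step of the Hodge filtration of $H^4(Z_t,\CC)$. Being rational, it is of type $(2,2)$. So is $\kappa$, and thus $t\in T$ by Step~1.

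We have shown that $o^{-1}(0)\subset T$. By \eqref{eq:21}, the analytic set $o^{-1}(0)$ has dimension at least $42-21=21$ at the origin. Since $T$ is smooth of dimension $21$, the two sets agree near the origin.

Let $\cX,\cY$ be the two families over $T$. The operator $D_t+u(t)+\bar\partial_T$ is a twisted $\bar\partial$-superconnection on the complex manifold $\cX\times_T\cY$. It is flat, because $\Theta(t)=0$ and both $\pi_t$ and $u(t)$ are holomorphic in $t$. A flat $\bar\partial$-superconnection is locally gauge equivalent to the Dolbeault complex of a bounded complex of holomorphic vector bundles; see \cite[Lemma 4.5]{Blo} or \cite[Section 5]{BSW}. Its sheaf of sections is therefore a twisted perfect complex $\cK$, and its derived restrictions $\cK_t$ are defined by the operators $D_t+u(t)$. In particular $\cK_0\cong K$. The twist is unchanged. The complex of $C^\infty$ bundles underlying $\cK_t$ has the same terms as $E$, so $\ch(\cK_t)=\ch(K)$.

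\medskip\noindent{\it Step 5: The deformed complex gives an equivalence.}
Using the projections from $\cX\times_T\cX\times_T\cY$, put
\[\cQ:=Rp_{12*}(p_{13}^*\cK^\vee\otimes p_{23}^*\cK)[2n].\]
By Grauert's theorem this is a twisted perfect complex on $\cX\times_T\cX$. Its derived fibre at a point $(x,x')$ over $t$ is $R\Hom(\cK_{t,x},\cK_{t,x'})[2n]$. Since $K^\vee[2n]$ is the kernel inverse to $K$, the derived restriction of $\cQ$ to the central fibre is $\cO_\Delta$.

By Nakayama's lemma and the local criterion of flatness, $\cQ$ is a $T$-flat sheaf near the central fibre, and it is locally generated by one section. By properness we may shrink $T$ so that this holds everywhere. So $\cQ$ is a twisted line bundle on a closed subspace which is flat over $T$ with central fibre $\Delta$. After shrinking $T$ again, this subspace is smooth over $T$ with connected fibres of dimension $2n$. It contains the relative diagonal, because each $\cK_{t,x}$ has non-zero rank and hence a non-zero endomorphism. It is thus equal to the relative diagonal. We conclude that
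\[\Ext^*(\cK_{t,x},\cK_{t,x'})=0\quad(x\neq x'),\qquad\dim\Ext^i(\cK_{t,x},\cK_{t,x})=\binom{2n}{i}.\]

The period of $X_{t_1}$, for $t\in T$, runs through a neighbourhood of $\sigma_X$. If this period is projective, then so is its image under $F$. In that case $X_{t_1}$ and $Y_{t_2}$ are varieties and $\cK_t$ is algebraic by GAGA. The canonical bundles are trivial, so $\cK_t$ induces an equivalence by the twisted form of the criterion of Bondal--Orlov and Bridgeland \cite[Theorem 3.2.1]{Cal}. It has type $\tau_\psi$ because $\ch(\cK_t)=\ch(K)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:torelli}(1)}

\begin{proposition}\label{prop:realize}
Let $\psi\in\Gamma$ have non-zero rank and let $\sigma$ be a projective period. There are marked varieties $X,Y$ with periods $\sigma,F_\psi(\sigma)$ and a kernel from $(X,A_\psi)$ to $(Y,B_\psi)$ which realizes $\psi$.
\end{proposition}
\begin{proof}
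Replacing $\psi$ by $-\psi$, we may assume $r(\psi)>0$. Call a projective period \emph{good} if the conclusion holds for it. The condition on the kernel says that it has type $\tau_\psi$.

We first show that a rational period $\sigma$ is good. Let $\tilde\sigma$ and $\chi$ be as in Lemma~\ref{lem:factor}. The real and imaginary parts of $\chi^{-1}(\tilde\sigma)$ span a rational positive plane in $f^\perp=\Lambda_\RR\oplus\RR f$. Hence $\chi^{-1}(\tilde\sigma)=\bfe^C(\sigma')$ for a rational period $\sigma'$ and some $C\in\Lambda_\QQ$. Let $W$ be a marked variety with period $\sigma'$. Since $f$ and $\psi^{-1}(f)$ are orthogonal to $\tilde\sigma$, Lemma~\ref{lem:elementary} applies to $(W,C)$ and each of $\chi$ and $\psi\chi$. By (K2), the targets of the two resulting kernels have twisted periods $\tilde\sigma=\bfe^{A_\psi}(\sigma)$ and $\psi(\tilde\sigma)=-\bfe^{B_\psi}(F_\psi\sigma)$. Composing the inverse of the first kernel with the second, and using (K3), we see that $\sigma$ is good.

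Next, let $\Gamma'$ be the group of all $\gamma\in\Mon$ such that
\[\gamma':=F_\psi\gamma F_\psi^{-1}\in\Mon,\qquad\gamma A_\psi-A_\psi\in\Lambda,\qquad\gamma'B_\psi-B_\psi\in\Lambda.\]
It has finite index in $O(\Lambda)$. Suppose that $\sigma$ is good, and compose the markings of $X$ and $Y$ with $\gamma$ and $\gamma'$. The twist of the kernel is unchanged, and its type becomes $\gamma'\tau_\psi\gamma^{-1}=\tau_\psi$. So the set of good periods is $\Gamma'$-invariant.

Finally let $\sigma$ be any projective period. By Lemma~\ref{lem:ratner}, the closure of $\Gamma'\sigma$ contains a rational period, which is good. By Proposition~\ref{prop:open}, some point of $\Gamma'\sigma$ is good. Hence $\sigma$ is good.
\end{proof}

Let $\psi:\tH(X,A,\ZZ)\to\tH(Y,B,\ZZ)$ be as in Theorem~\ref{thm:torelli}(1). The map
\begin{equation}\label{eq:dual}
-\id_{H^2}\oplus\id_U:\tH(Y,B,\ZZ)\to\tH(Y,-B,\ZZ)
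\end{equation}
is an orientation-reversing $\theta$-compatible Hodge isometry, and $[-B+\delta_w/2]=-[B+\delta_w/2]$. So we may assume $\epsilon=1$. After marking $X$ and $Y$, we have $\psi\in\Gamma$. By Lemma~\ref{lem:move} with $y=\psi^{-1}(f)$, we may replace $\psi$ by $\psi\gamma$ and assume $r(\psi)\neq0$. Let $X',Y'$ be the varieties given by Proposition~\ref{prop:realize} for the period $\sigma_X$. By \eqref{eq:hodge}, (K3) and Theorem~\ref{thm:D},
\[D(X,A)\cong D(X',A_\psi)\cong D(Y',B_\psi)\cong D(Y,B).\]
This proves Theorem~\ref{thm:torelli}(1).\qed

\section{Proof of Theorem \ref{thm:torelli}(2)}
By \eqref{eq:dual} we may assume $\epsilon=1$. We mark $X$ and $Y$, so that $D(X,A)\cong D(Y,B)$. By Theorem~\ref{thm:D}, we are free to replace $X$ and $Y$ by other marked varieties with the same periods.

Put $N(X):=\QQ e\oplus\NS(X)_\QQ\oplus\QQ f$. Call a vector of $N(X)$ \emph{accessible} if it equals $\tau(f)$, where $\tau$ is the type of a kernel with target $(X,A)$ which realizes an element of $\Gamma$. Lemma~\ref{lem:move} with $y=f$ gives a Hodge isometry $\gamma\in\Gamma$ of $\tH(X,A,\ZZ)$ of non-zero rank. We apply Proposition~\ref{prop:realize} to $\gamma$ and $\sigma_X$, and we replace $X$ by the target variety, which has the same period by \eqref{eq:hodge}. By (K3), the vector $r(\gamma)\bfe^{B_\gamma-A}(e)$ is now accessible. Tensoring with line bundles shows that its images under $\bfe^\lambda$, $\lambda\in\NS(X)$, are accessible too. We do the same for $Y$. Thus we may assume:
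\begin{equation}\label{eq:span}
\text{the accessible vectors span $N(X)$, and likewise for $N(Y)$.}
\end{equation}
We now fix a kernel $K$ from $(X,A)$ to $(Y,B)$.

\subsection{Existence of a type}
For untwisted kernels the following lemma is Taelman's theorem \cite[Theorem A]{Tae}.

\begin{lemma}\label{lem:type}
The kernel $K$ has a type.
\end{lemma}
\begin{proof}
We identify $\so(\tL_\CC)$ with $\bigwedge^2\tL_\CC$. Put $V_X:=\CC e\oplus H^{1,1}(X)\oplus\CC f$, a space of dimension $23$, and
\[W_K:=\{(x,y)\in V_X\oplus V_Y:\ \Phi_K^H\circ(\bar\sigma_X\wedge x)=(\bar\sigma_Y\wedge y)\circ\Phi_K^H\}.\]
Both projections of $W_K$ are injective.

\medskip\noindent{\it Step 1:} We show that, for any kernel, the subspace of $W_K$ defined by $\langle x,f\rangle=\langle y,f\rangle=0$ has dimension at least $21$.

The operators $\bar\sigma_X\wedge x$ with $x\in H^{1,1}(X)\oplus\CC f$ are exactly the operators $\iota_\varphi+\beta$, where $\iota_\varphi$ is contraction with $\varphi\in H^1(T_X)$ and $\beta\in H^2(\cO_X)$ acts by cup product. Indeed, up to non-zero scalars, $x\wedge f$ is cup product with $x\in H^2(X,\CC)$, and $\bar\sigma_X\wedge e$ is the Lefschetz dual of $\sigma_X$, which is contraction with the bivector $\sigma_X^{-1}$. For $x\in H^{1,1}(X)$, their commutator $\bar\sigma_X\wedge x$ is contraction with $\sigma_X^{-1}(x)\in H^1(T_X)$.

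We now use a standard computation with the Atiyah class; compare \cite{BF}. With the notation $Z,E,d,\nabla,D_0$ of Proposition~\ref{prop:open}, for arbitrary Hermitian metrics, put $\Omega:=\frac{i}{2\pi}(\nabla+d)^2$. Then $[D_0,\Omega]=0$, and $\str\exp(\Omega)$ represents $\ch(K)$. On Dolbeault representatives, define a linear map
\[H^1(T_Z)\oplus H^2(\cO_Z)\to\Ext^2(K,K),\qquad(\varphi,\beta)\mapsto\iota_\varphi\Omega+\beta\cdot\id.\]
The source has dimension $44$, so by Lemma~\ref{lem:ext} the null space has dimension at least $21$. Suppose that $\iota_\varphi\Omega+\beta\cdot\id=[D_0,c]$. Since $\iota_\varphi$ is a derivation,
\[(\iota_\varphi+\beta)\str\exp(\Omega)=\str\bigl([D_0,c]\exp(\Omega)\bigr)=\bar\partial\str\bigl(c\exp(\Omega)\bigr).\]
Moreover $\iota_\varphi$ kills $\sqrt{\td}$, as this class remains of Hodge type under deformation. So $\iota_\varphi+\beta$ kills $\ch(K)\sqrt{\td}$. Writing $\varphi=\varphi_X+\varphi_Y$ and $\beta=\beta_X+\beta_Y$, this means that
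\[\Phi_K^H\circ(\iota_{\varphi_X}-\beta_X)=(\iota_{\varphi_Y}+\beta_Y)\circ\Phi_K^H.\]
The claim follows.

\medskip\noindent{\it Step 2:} Let $a\in N(X)$ and $b\in N(Y)$ be accessible by means of kernels $K_1$ and $K_2$. Applying Step~1 to $K_2^{-1}\circ K\circ K_1$ and using (K2), we get
\begin{equation}\label{eq:W}
\dim\{(x,y)\in W_K:\langle x,a\rangle=\langle y,b\rangle=0\}\geq21.
\end{equation}
Write $\dim W_K=21+c$ with $0\leq c\leq2$. We have $\dim N(X)\geq3$, and $W_K$ has codimension $2-c$ in $V_X$. By \eqref{eq:span}, the linear forms $\langle x,a\rangle$ with $a$ accessible span a subspace of $W_K^\vee$ of dimension at least $c+1$. The same holds for the forms $\langle y,b\rangle$. If $c=0$, we can choose $a$ so that the first form is non-zero. If $c=1$, we can choose $a$ and $b$ so that the two forms are independent. Both contradict \eqref{eq:W}, so $\dim W_K=23$.

Thus $\Phi_K^H$ conjugates $\bar\sigma_X\wedge V_X$ onto $\bar\sigma_Y\wedge V_Y$. Being real, it also conjugates $\sigma_X\wedge V_X$ onto $\sigma_Y\wedge V_Y$. These subspaces generate $\so(\tL_\CC)$, so $\Phi_K^H$ induces an automorphism of $\so(\tL_\QQ)$. Since $\tL$ has odd rank, every such automorphism is conjugation by an element of $SO(\tL_\QQ)$.
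\end{proof}

\subsection{Reduction to trivial Brauer classes}
By Lemma~\ref{lem:type} and (K2), $K$ realizes a rational Hodge isometry $\psi$ between the twisted extended Mukai lattices. It remains to show that $\psi$ is integral and $\theta$-compatible. This property depends only on the double coset $\Gamma\psi\Gamma$.

The type $\tau$ of $K$ maps $N(X)$ onto $N(Y)$. By \eqref{eq:span}, there is an accessible $a$ with $\langle\tau(a),f\rangle\neq0$. Composing $K$ with the corresponding kernel, we may assume $r(\psi)\neq0$. By \eqref{eq:hodge} and (K3) we may assume that $A=A_\psi$ and $B=B_\psi$. Proposition~\ref{prop:open} now applies to $K$.

Choose a rational period $\sigma_0$ in the open neighbourhood of $\sigma_X$ given by that proposition. Choose $x,y\in\Lambda\cap\sigma_0^\perp$ which span a negative definite plane and satisfy $F_\psi(y)\in\Lambda$. As the integer $l$ tends to infinity, the rational plane spanned by
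\[A+\delta/2+lx\qquad\text{and}\qquad F_\psi^{-1}(B+\delta/2)+ly\]
tends to the plane spanned by $x$ and $y$. We project the plane of $\sigma_0$ to its orthogonal complement. For large $l$ this gives a rational period $\sigma$ in our neighbourhood. Let $X',Y'$ be the corresponding varieties, and put $\lambda:=lx$ and $\mu:=lF_\psi(y)$. Then
\[A+\lambda+\delta/2\in\NS(X')_\QQ,\qquad B+\mu+\delta/2\in\NS(Y')_\QQ.\]
By (K4) and (K3), the isometry $\bfe^\mu\psi\bfe^{-\lambda}$ is realized from $(X',-\delta/2)$ to $(Y',-\delta/2)$. We may therefore assume that $K$ is an untwisted kernel, of type $\bfe^{\delta/2}\psi\bfe^{-\delta/2}$.

\subsection{End of proof}
Consider the automorphisms of $H^*(X,\QQ)$ which are composites of parallel transport operators and cohomological transforms of untwisted equivalences. Their types form a group, the derived monodromy group, which we write as $\bfe^{\delta/2}G\bfe^{-\delta/2}$. Any two markings are related by parallel transport, so $\psi\in G$. By \cite[Theorem 8.1]{Bec} (see also \cite[Theorem 12.2]{Mobs}),
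\[\Gamma\subset G\subset O(\tL).\]
Hence $\psi$ is integral. For $n\leq3$ every automorphism of $\ZZ/m$ is $\pm1$, so $\psi$ is $\theta$-compatible. Assume that $n\geq4$.

By \cite[Theorem 1.14.2]{Nik}, there is $g\in O(\Lambda)$ acting on the discriminant group in the same way as $\psi$. Composing it with the reflection in a vector of square $2$ if necessary, we get $g\in\psi\Gamma\subset G$. The class $\delta/2$ is the only element of order $2$ in the discriminant group, so $(g\delta-\delta)/2\in\Lambda$. Thus $\bfe^{-\delta/2}g\bfe^{\delta/2}=\bfe^{(g\delta-\delta)/2}g$ lies in $G$. In other words, $g$ is the type of an automorphism $\Phi$ of the above kind.

The automorphism $\Phi$ preserves the lattice $\ch(K_{\mathrm{top}}(X))\sqrt{\td}$, as each of its factors respects these lattices. It preserves the grading, because $g$ commutes with the grading operator. The group $H^*(X,\ZZ)$ is torsion-free \cite{M07}, so the leading terms of the elements of this lattice are exactly the homogeneous integral classes \cite[Section 2.5]{AH}. Hence $\Phi$ preserves $H^*(X,\ZZ)$. Moreover $\Phi(x\cup y)=\pm gx\cup gy$ for $x,y\in\Lambda$. So $\Phi$ acts on
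\[Q:=H^4(X,\ZZ)/\mathrm{Sym}^2H^2(X,\ZZ).\]

By Markman's theorem (\cite[Theorem 1.10]{M10}, \cite[Theorem 9.3]{M11}), $Q$ is a unimodular lattice of rank $24$ in which the image $\bar c_2$ of $c_2(X)$ has positive square. Moreover there is an isometry $\iota:\Lambda\to\bar c_2^\perp$, canonical up to sign, which is a morphism of Hodge structures on every deformation of $X$. The Hodge operators of these deformations span $\so(\Lambda_\CC)$. So $\iota$ is $\so(\Lambda_\QQ)$-equivariant, and $Q_\QQ=\iota(\Lambda_\QQ)\oplus\QQ\bar c_2$ is the sum of the standard and the trivial representation.

By Schur's lemma, $\Phi\circ\iota=c\,\iota\circ g$ and $\Phi(\bar c_2)=c'\bar c_2$ for scalars $c,c'$. These are $\pm1$, since $\Phi$ is an automorphism of the abelian group $Q$. Thus $\Phi$ is an isometry of the unimodular lattice $Q$ which acts by a sign on the orthogonal complement of $\iota(\Lambda)$. It then acts by a sign on the discriminant group of $\iota(\Lambda)$. So $g$, and with it $\psi$, is $\theta$-compatible. This proves Theorem~\ref{thm:torelli}(2).\qed

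\section{Proof of Theorems \ref{thm:main} and \ref{thm:k3}}
Put $j:=k-n+1$. Then
\begin{equation}\label{eq:shift}
\frac{j\delta_v}{m}+\frac{\delta_v}{2}=\frac{k\delta_v}{m},
\end{equation}
so the lattice attached to $D^b(X,[k\theta_v])$ by Theorem~\ref{thm:torelli} is $\tH(X,j\delta_v/m,\ZZ)$.

\subsection{Proof of Theorem \ref{thm:k3}}
The Markman--Mukai lattices of $M_w$ and $S^{[n]}$ are both $\tH(S,\ZZ)$, with distinguished vectors $w$ and $v=(1,0,1-n)$. We can take $\delta_v=(1,0,n-1)$, so $[\theta_v]=0$. In the lattice $N:=\tH^{1,1}(S,\ZZ)\oplus U$, the vectors $v+jf$ and $w+jf$ have square $m$. Their divisibilities are $1$ and $d:=\gcd(j,\dv(w))$.

Suppose that $d=1$. As $N$ contains two orthogonal hyperbolic planes, Eichler's criterion gives a product of integral transvections of $N$ which sends $w+jf$ to $v+jf$. It extends to a Hodge isometry of $\tH(S,\ZZ)\oplus U$. Lemma~\ref{lem:perp} and Theorem~\ref{thm:torelli}(1) give
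\[D^b(M_w,[k\theta_w])\cong D^b(S^{[n]},[\pm k\theta_v])=D^b(S^{[n]}).\]

Conversely, suppose that these categories are equivalent. By Theorem~\ref{thm:torelli}(2) and Lemma~\ref{lem:perp}, the orthogonal complements of $v+jf$ and $w+jf$ in $N$ are isometric. Their discriminants have absolute values $m\,|\mathrm{disc}\,N|$ and $m\,|\mathrm{disc}\,N|/d^2$. Hence $d=1$.\qed

\subsection{Proof of Theorem \ref{thm:main}}
If $\gcd(j,m)=1$, then statement (1) follows from Proposition~\ref{prop:lattice}, Theorem~\ref{thm:torelli}(1) and \eqref{eq:shift}.

Conversely, assume (1). Let $S$ be a $K3$ surface with $\Pic(S)=\ZZ H$ and $H^2=m$. The vector $w=(0,H,0)$ is primitive, with square $m$ and divisibility $m$. Applying (1) to $M_w$ and $S^{[n]}$, we get $D^b(M_w,[k\theta_w])\cong D^b(S^{[n]})$. By Theorem~\ref{thm:k3}, $\gcd(j,m)=1$.

For $k=n$ we have $j=1$, so Conjecture~\ref{conj} holds.\qed

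\begin{remark}
Theorem~\ref{thm:torelli} also shows how much of $L(X)$ is remembered by $D^b(X,[n\theta_v])$. The map $x\mapsto x+\langle x,v\rangle e$ embeds $L(X)$ in $(v+f)^\perp$, and the orthogonal complement is generated by $v+f+me$, which has square $-m$. By Lemma~\ref{lem:perp}, there is a Hodge isometry $\tH(X,\delta_v/m,\ZZ)\cong L(X)\oplus\langle-m\rangle$. So the category, taken up to passing to its opposite, carries the same information as the Hodge lattice $L(X)\oplus\langle2-2n\rangle$ together with the class $\pm\theta_v$.
\end{remark}

\end{document}
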